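\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{On the Discrepancy of Numbers in Different Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

What does the expansion of a real number in one base reveal about its expansion in another?
Bases with a common power, called multiplicatively dependent, have the same normal numbers.
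Schmidt \cite{Sch61} showed that nothing else constrains the set of bases to which a number is
normal. Becher and Slaman \cite{BS} gave this independence a logical form: every $\Pi^0_3$ set of
bases closed under dependence is the set of bases of normality of a computable real. They deduced
that normality to at least one base is $\mathbf\Sigma^0_4$-complete. They also showed that the
discrepancy in one base can tend to zero arbitrarily slowly while in all independent bases it
stays below a fixed computable function.

We prove that the discrepancy functions themselves can be chosen in advance, for all independent
bases at once. Let $\Delta_r(\xi;N)$ be $N$ times the discrepancy of $\xi,r\xi,\dots,r^{N-1}\xi$
modulo one. For each base $r$ that is not a perfect power, take any nondecreasing function
$\phi_r\ge0$, subject only to the condition that the slopes add up to less than one.
Theorem~\ref{main} produces a real $\xi$, computable from the data, such that for every such $r$
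\[
 \Delta_r(\xi;N)=\phi_r(N)+O\bigl((\log N)^5\bigr).
\]
The functions may also oscillate, provided that they do so slowly. Normality to base $r$ records
only whether $\phi_r(N)=o(N)$. The results of \cite{BS} just mentioned therefore follow, and
Theorems~\ref{logic}, \ref{borel} and~\ref{rates} give them in stronger forms.

Since \cite{BS}, Becher, Bugeaud and Slaman \cite{BBS} have characterized the sets of bases of
simple normality, and Nandakumar and Pulari \cite{NP} have prescribed finite-state dimensions in
different bases. These results concern deviations of order $N$. For smaller deviations,
Levin \cite{Lev} obtained $\Delta_r=O((\log N)^2)$ in one base. The best bound for all bases that
we know from the literature is $\Delta_r=O(N^{1/2})$, due to Aistleitner, Becher, Scheerer and
Slaman \cite{ABSS}. Our concern is the main term. It may be of order $N$ in some bases and zero in
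others, so a fixed proportion of the digits in one base must be overwritten at no more than a
polylogarithmic cost to any independent base.

The proof has two parts. First, we locate a small set of positions in base $s$ such that random
digits there make each block of digits in an independent base almost exactly uniform, whatever is
written in the other positions. The use of random digits in one base to obtain normality in another
goes back to Cassels \cite{Cas} and Schmidt \cite{Sch60}. Their estimates hold on average over
blocks, whereas we need one for every block. Second, we remove the random fluctuations by
occasionally biasing one digit against the accumulated error. This step adapts the self-balancing
walk of Alweiss, Liu and Sawhney \cite{ALS}. Related feedback methods for the discrepancy of
independent random points appear in \cite{DFGR,BJSS}.

\section{Theorems}

\begin{notation}
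A \emph{base} is an integer at least $2$, and $M$ is the set of bases that are not perfect powers.
Each base $q$ is $r^j$ for a unique $r\in M$, its \emph{root}. Two bases are \emph{independent} if
their roots differ. Logarithms are to base $2$. We write $\{x\}$ for the fractional part of $x$,
$\|x\|$ for its distance to the nearest integer, and $\osc f$ for $\sup f-\inf f$.
\end{notation}

\begin{definition}
For a base $q$, a real $\xi$ and $0\le\theta\le1$, let
\[
 F_q(\xi;N,\theta)=\#\{0\le n<N:\{q^n\xi\}<\theta\}-\theta N,\qquad
 \Delta_q(\xi;N)=\osc F_q(\xi;N,\cdot).
\]
\end{definition}

The discrepancy of $(\{q^n\xi\}:0\le n<N)$ is $\Delta_q(\xi;N)/N$. Thus $\xi$ is normal to base $q$
when $\Delta_q(\xi;N)=o(N)$. It is simply normal to base $q$ when $F_q(\xi;N,a/q)=o(N)$ for
$a=1,\dots,q$.

\begin{definition}
The \emph{slope} of $\phi:\N\to[0,\infty)$ is $\sigma(\phi)=\limsup_N(\phi(N+1)-\phi(N))$. The
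function is \emph{slow} if $|\phi(N+1)-\phi(N)|\le(\log N)^{-2}$ for all large $N$.
\end{definition}

\begin{theorem}\label{main}
For each $r\in M$ let $\phi_r:\N\to[0,\infty)$ be nondecreasing or slow, and suppose that
$\sum_r\sigma(\phi_r)<1$. There is a real $\xi$ with the following properties for every $r\in M$
and every power $q=r^j$.
\begin{enumerate}
\item $\Delta_r(\xi;N)=\phi_r(N)+O((\log N)^5)$.
\item $\Delta_q(\xi;N)=(\mu_q+o(1))\,\phi_r(jN)+O((\log N)^5)$ for a constant $\mu_q>0$.
\item If $\phi_r(N)=o(N)$, then $\xi$ is normal to base $q$. Otherwise $\xi$ is not simply normal
to base $q$.
\end{enumerate}
Furthermore, $\xi$ is uniformly computable from the functions $\phi_r$, the set of $r$ for which
$\phi_r$ is to be treated as slow, and any rationals $c_r>\sigma(\phi_r)$ with $\sum_rc_r\le1$.
\end{theorem}

The implied constants depend on the base and on the data. For example, one computable real has
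discrepancy asymptotic to $N^{-1/3}$ in base $2$, to $1/\log N$ in base $3$, to $(\log N)^6/N$ in
base $5$, and to $0.99$ in base $6$.

\begin{remark}
Every function $\Delta_r$ has increments in $[-1,1]$, so the bound $1$ on the slopes cannot be
raised. For the same reason, given arbitrary reals $y_r$, the theorem applies to
$\phi_r(N)=2^{-r}\max_{n\le N}\Delta_r(y_r;n)$. Up to constant factors and the error term, any
running maxima that occur separately in the bases of $M$ therefore occur together.
\end{remark}

\begin{remark}
The theorem is false for arbitrary functions with small increments, even in one base. Suppose that
$\Delta_r(\xi;2^i)=o(2^i)$. Every limit of the empirical measures of $(\{r^n\xi\})$ is then invariant
and at most twice Lebesgue measure. By ergodicity it is Lebesgue measure, so $\xi$ is normal. This
excludes every positive multiple of the distance from $N$ to the nearest power of two.
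\end{remark}

\begin{remark}
The error term cannot be $o(\log N)$, because no sequence has discrepancy $o((\log N)/N)$
\cite{Sch72}. We do not determine the best power of the logarithm.
\end{remark}

For a computable real $\xi$, the bases in which $\Delta_r(\xi;N)=O((\log N)^5)$ form a $\Sigma^0_2$
set, contained in the $\Pi^0_3$ set of bases of normality. Every such pair of subsets of $M$
occurs. The case $R_0=\emptyset$ contains Theorem~2 of \cite{BS}.

\begin{theorem}\label{logic}
Let $R_0\subseteq R\subseteq M$, where $R_0$ is $\Sigma^0_2$ and $R$ is $\Pi^0_3$. There is a real
$\xi$, computable uniformly in the defining formulas, such that for every base $q$ with root $r$:
\begin{enumerate}
\item if $r\in R_0$, then $\Delta_q(\xi;N)=O((\log N)^5)$;
\item if $r\in R\setminus R_0$, then $\xi$ is normal to base $q$, but $\Delta_q(\xi;N)$ is not
$o(N/\log N)$;
\item if $r\notin R$, then $\xi$ is not simply normal to base $q$.
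\end{enumerate}
\end{theorem}

The next theorem contains Theorem~1 of \cite{BS}.

\begin{theorem}\label{borel}
Let $U$ be the set of reals normal to some base and $U'$ the set of reals simply normal to some
base. Every set between $U$ and $U'$ is $\mathbf\Sigma^0_4$-hard, and the set of indices of its
computable elements is $\Sigma^0_4$-hard. In particular, $U$ and $U'$ are complete in both senses.
\end{theorem}

The last theorem gives Theorems~4 and~5 of \cite{BS} with rates that are optimal up to a power of
$\log N$.

\begin{theorem}\label{rates}
(1) Let $s$ be a base and let $f:\N\to\Q$ decrease to $0$. There is an absolutely normal real $\xi$,
computable from $f$, such that $\Delta_s(\xi;N)>Nf(N)$ for all large $N$, while
$\Delta_q(\xi;N)=O((\log N)^5)$ for every $q$ independent of $s$.

(2) Let $R$ be any set of bases closed under dependence. There is a real $\xi$, computable from $R$,
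which satisfies $\Delta_q(\xi;N)=O((\log N)^5)$ for $q\in R$ and is simply normal to no base outside
$R$.
\end{theorem}

\section{Lemmas}

\subsection{On Powers of Independent Bases}

Fix an integer $\beta\ge1$, a base $s\le2^\beta$, and integers $m_0\ge0$ and $v$ with
$V=s^v\ge2^{\beta+2}$. Put $m_j=m_0+jv$. For a base $b\le2^\beta$ independent of $s$, let $n_i$ be
least with $b^{n_i}\ge s^{m_i}$, and put $x_i=b^{n_i}/s^{m_i}\in[1,b)$.

\begin{definition}
The index $j$ \emph{serves} the pair $(b,i)$ if $\|hx_iV^{i-j}\|>V^{-4}$ for all integers
$1\le h\le V^2$.
\end{definition}

Lemma~\ref{passage} will show that in this case random digits in base $s$ just before position
$m_j$ randomize the digits in base $b$ near position $n_i$.

\begin{lemma}\label{gap}
(1) The index $i+3$ serves $(b,i)$.

(2) Let $A\ge3$ and $B\ge8A$ be integers, with $B$ even. Call $i\ge B$ \emph{bad} if no $j$ in
$[i-B,i-A]$ serves $(b,i)$. Among any $B/2$ consecutive integers, at most $9\beta^2A$ are bad.
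\end{lemma}

\begin{proof}
For (1), note that $V^{-3}\le hx_iV^{-3}\le b/V\le1/2$.

For (2), let $i$ be bad. For each $j\in[i-B,i-A]$ choose integers $1\le h_j\le V^2$ and $a_j$ with
$|h_jx_iV^{i-j}-a_j|\le V^{-4}$. For consecutive indices,
\[
 |Vh_{j-1}a_j-h_ja_{j-1}|\le V^{-1}+V^{-2}<1,
\]
so this integer is zero. Hence $\rho_i=a_j/(h_jV^{i-j})$ does not depend on $j$. Taking $j=i-B$
gives $|x_i-\rho_i|\le V^{-B-4}$. Taking $j=i-A$ shows that the positive rational $\rho_i$ has
numerator and denominator at most $V^{A+3}\le V^{2A}$.

Suppose that $i+d$ is also bad, where $0<d\le B/2$. Let
$\lambda=x_{i+d}/x_i=b^{n_{i+d}-n_i}/V^d$, which is less than $b$. The rational
$\rho_{i+d}-\lambda\rho_i$ has denominator at most $V^{4A+d}\le V^B$ and absolute value at most
$(1+b)V^{-B-4}<V^{-B}$. It therefore vanishes. So $\lambda$ has numerator and denominator at most
$V^{4A}$, and $|\ord_p\lambda|\le4Av\beta$ for every prime $p$.

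By independence there are primes $p,p'$ for which the integer
$D=\ord_pb\,\ord_{p'}s-\ord_{p'}b\,\ord_ps$ is not zero. Then
\[
 vd\le|vdD|=|\ord_{p'}b\,\ord_p\lambda-\ord_pb\,\ord_{p'}\lambda|\le8Av\beta^2 .
\]
Thus $d\le8\beta^2A$, which proves (2).
\end{proof}

\begin{lemma}\label{servers}
For rational $0<\eta<1$ there is a $P_0$, computable from $\beta$ and $\eta$ alone, with the
following property. For every integer $P\ge P_0$ there is a set $Y\subseteq[5,2P+3]$ of at most
$\eta P$ integers such that every pair $(b,i)$, with $b\le2^\beta$ independent of $s$ and
$2\le i\le2P$, is served by an element of $Y$.
\end{lemma}

\begin{proof}
Let $\epsilon=\eta2^{-\beta}/6$. Choose integers $\nu$ and $C$ with $(1-\epsilon)^\nu\le\epsilon$ and
$C\ge45\beta^2\nu/\epsilon$. Put $A_l=4(2C)^l$, $B_l=CA_l$ and $P_0=(A_\nu+5)/\epsilon$. The
intervals $[A_l,B_l]$ are disjoint.

Fix $b$. For each $0\le l<\nu$, Lemma~\ref{gap} shows that at most $(5P/B_l)\,9\beta^2A_l$ values
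$i\le2P$ are bad for $(A_l,B_l)$. So at most $\epsilon P$ values are bad for some $l$. At most
$\epsilon P$ values are less than $A_\nu+5$. For every other $i$, at least $\nu$ indices in $[5,2P]$
serve $(b,i)$.

Put each integer of $[5,2P]$ into $Y$ independently with probability $\epsilon$. Then add $i+3$ for
each pair $(b,i)$ that is not yet served. The expected size of $Y$ is at most
$2\epsilon P+2^\beta(2\epsilon P+2P(1-\epsilon)^\nu)\le\eta P$.
\end{proof}

\subsection{On Changing Bases}

The \emph{window} of a real at index $n$, in base $b$ and of length $\ell$, is the word formed by
its digits in positions $n+1,\dots,n+\ell$. An $s$-adic interval of \emph{level} $m$ has the form
$[as^{-m},(a+1)s^{-m})$.

Fix $\beta$, a rational $\eta\le1/10$ and an integer $u\ge100\beta$. Let $s\le2^\beta$ be a base, let
$T\ge0$ and $P\ge\max(P_0,22/\eta)$ be integers, and put $T'=T+Pu$. Let
$v=\lfloor u/\log s\rfloor$, so that $2^{u-\beta}<V\le2^u$. Let $m_0$ be least with
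$s^{m_0}\ge2^{T+u}$, and let $m_*$ be greatest with $s^{m_*}\le2^{T'}$. Then $m_{P-2}\le m_*$. Take
the first set $Y$ that satisfies Lemma~\ref{servers}.

\emph{Cell} $j$ consists of the positions $m_j+1,\dots,m_{j+1}$ in base $s$. It is \emph{available}
if $20\le j\le P-3$ and none of $j+1,\dots,j+5$ belongs to $Y$. At least $(1-6\eta)P$ cells are
available.

\begin{definition}
A \emph{passage} in base $s$ from $T$ to $T'$ starts with an interval $J$ of length at least
$2^{-T}$. It chooses uniformly an $s$-adic interval of level $m_0$ inside $J$. It fills the available
cells according to some given law, and the other positions in $(m_0,m_*]$ with independent uniform
digits. These three choices are independent. The result is an $s$-adic interval $J'\subseteq J$ of
level $m_*$. The \emph{rows} of the passage in a base $b$ are the indices $n$ with
\[
 2^{T+10u}\le b^n<2^{T'+10u}.
\]
\end{definition}

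Since $2^{-T'}\le|J'|<2^{\beta-T'}$, another passage can start from $J'$ and $T'$. We use the
Erd\H os--Tur\'an inequality (see \cite[Chapter~2]{KN}) in the following form. For a real random
variable $X$, an arc $I$ of the circle and an integer $H\ge1$,
\[
 \bigl|\Pr(\{X\}\in I)-|I|\bigr|=O\Bigl(\frac1H+\sum_{h=1}^H\frac{|\E e^{2\pi ihX}|}{h}\Bigr),
\]
with an absolute constant.

\begin{lemma}\label{passage}
Let a passage in base $s$ with result $J'$ be followed by a passage in any base at most $2^\beta$.
Let $\xi$ be a point of the final interval, chosen in any way, and let $y$ be a uniform point of
$J'$. Suppose that $b\le2^\beta$, that $b^\ell\le2^{u/10}$, and that $u$ exceeds an absolute
constant. For each row $n$ of the first passage in base $b$, the law of the window of $\xi$ at $n$
is within $2^{-u/2}$, in total variation, of
\begin{enumerate}
\item the uniform law, if $b$ is independent of $s$;
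\item the law of the window of $y$ at $n$, if $b=s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The intervals among which the second passage first chooses cover $J'$, except for a proportion at
most $2^{1-u}$. The first twenty cells of that passage receive uniform digits. So we can couple $y$
with $\xi$ in such a way that $|\xi-y|\le2^{-T'-20u}$ with probability at least $1-2^{1-u}$. On this
event the windows agree, unless $\{b^ny\}$ is within $2^{-10u}$ of a multiple of $b^{-\ell}$.

Suppose that $b=s$. If $n+\ell\le m_*$, the windows always agree. Otherwise $\{b^{n+\ell}y\}$ is
uniform, and the exception has probability at most $2b^\ell2^{-10u}$. This proves (2).

Suppose that $b$ is independent of $s$. Choose $i$ with $s^{m_i}\le b^n<s^{m_{i+1}}$. Then
$2\le i\le2P$ and $b^{n-n_i}<V$. Let $j\in Y$ serve $(b,i)$. Cells $j-5,\dots,j-1$ are not available.
Their digits contribute $Ws^{-m_j}$ to $y$, where $W$ is uniform on $\{0,\dots,V^5-1\}$ and
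independent of the other digits of $y$. This is also true when these cells extend beyond $m_*$. For
$1\le h\le V$ we have
\[
 \|hb^ns^{-m_j}\|=\|hb^{n-n_i}x_iV^{i-j}\|>V^{-4}.
\]
Summing a geometric progression bounds the $h$th Fourier coefficient of the law of $\{b^ny\}$ by
$1/V$. By Erd\H os--Tur\'an, this law gives each arc its length up to $O(u/V)$. Hence the distance
of the window of $y$ from the uniform law, and the probability of the exception, are both
$O(b^\ell u2^{\beta-u})$. This proves (1).
\end{proof}

\subsection{On Counting Blocks}

Let $r\in M$. For an integer $m$, let $\chi(m)$ be $1-1/r$ if $r$ divides $m$, and $-1/r$ otherwise.
For a power $q$ of $r$ put
\[
 \tau_q(\theta)=\sum_{i\ge1}\int_0^\theta\chi(\lfloor q^iy\rfloor)\,dy\qquad(0\le\theta\le1).
\]
This function will describe the effect of one biased digit on $F_q$. Its $i$th term is at most
$r/q^i$ in absolute value. So $|\tau_q|\le2$, and $\tau_q$ varies by at most $(\ell+4)q^{-\ell}$ on
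an interval of length $q^{-\ell}$. Since $\tau_q(1/q)>0=\tau_q(0)$, the computable number
$\osc\tau_q$ is positive. If $b=q^h$, the substitution $y\mapsto\{q^dy\}$ gives
\begin{equation}\label{tau}
 \sum_{d=0}^{h-1}\ \sum_{c=0}^{q^d-1}
 \Bigl(\tau_b\Bigl(\frac{c+\theta}{q^d}\Bigr)-\tau_b\Bigl(\frac c{q^d}\Bigr)\Bigr)
 =\sum_{d=0}^{h-1}\sum_{i\ge1}\int_0^\theta\chi(\lfloor q^{hi-d}y\rfloor)\,dy=\tau_q(\theta).
\end{equation}

Fix a power $b$ of $r$ and a length $\ell$. For a word $z\in\{0,\dots,b-1\}^\ell$ define a vector
$g(z)$, with one coordinate for each nonempty word $p$ of length at most $\ell$, by
\[
 g_p(z)=\mathbf1[z\text{ ends in }p]-\tfrac1b\,\mathbf1[z^-\text{ ends in }p^-].
\]
Here the superscript deletes the last letter. In the Euclidean norm, $|g(z)|^2\le\ell$. The average
of $g(z)$ over the last letter of $z$ is zero. For uniform $z$, put
\[
 \Gamma=\E\,g(z)g(z)^{\mathsf T},\qquad\gamma=\E\,\chi(z_\ell)g(z).
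\]
Then $0\le\Gamma\le\ell I$, $|\gamma|^2\le\ell$, and $\ip w\gamma^2\le\ip w{\Gamma w}$ for all $w$.
The next lemma is a finite form of Gordin's martingale decomposition \cite{Gor}.

\begin{lemma}\label{blocks}
For each multiple $\theta\in[0,1]$ of $b^{-\ell}$ there is a rational vector $w_\theta$ with
$|w_\theta|^2\le b\ell$ and $\ip{w_\theta}\gamma=\tau_b(\theta)$ which has the following property.
If $z^{(n)}$ is the window of a real $\xi$ at $n$, then for every finite interval $L$ of indices,
\[
 \Bigl|\sum_{n\in L}\bigl(\mathbf1[\{b^n\xi\}<\theta]-\theta\bigr)
 -\sum_{n\in L}\ip{w_\theta}{g(z^{(n)})}\Bigr|\le3\ell .
\]
\end{lemma}

\begin{proof}
Let $f(z)=\mathbf1[\sum_iz_ib^{-i}<\theta]$ and
$f_i=\E[f\mid z_1,\dots,z_i]-\E[f\mid z_1,\dots,z_{i-1}]$. As a function on words of length $i$,
$f_i$ is bounded by $1$ and is nonzero on at most $b$ words. Let $w_\theta$ have coordinate
$f_{|p|}(p)$ at $p$. Since $f_i$ has average zero over its last letter,
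\[
 \ip{w_\theta}{g(z)}=\sum_{i=1}^\ell f_i(z_{\ell-i+1},\dots,z_\ell).
\]
It follows that $\ip{w_\theta}\gamma=\sum_{i\le\ell}\E\,\chi(z_i)f(z)=\tau_b(\theta)$.

Sum the displayed identity over the windows $z^{(n)}$, and group the terms by the position of their
first letter. A complete group adds up to $f(z^{(n)})-\theta$ for some $n\in L$, and all but at most
$\ell$ elements of $L$ arise in this way. There are at most $2\ell$ incomplete groups. Each
telescopes to a difference of two conditional expectations of $f$, so has absolute value at most $1$.
\end{proof}

\subsection{On Self-Correcting Sums}

Keep $g$ and $\Gamma$ as above. Let $K,\Lambda\ge1$ and $\kappa=(288K^2\Lambda\ell)^{-1}$. A vector $S$
is \emph{safe} if $\kappa|\ip S{g(z)}|\le1/2$ for all $z$.

\begin{lemma}\label{balance}
Let $S_0=0,S_1,\dots$ be random vectors adapted to a filtration $(\mathcal F_t)$. Suppose that
whenever $S_t$ is safe and $|w|\le1/(K\sqrt\ell)$,
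\[
 \E\bigl[e^{\ip w{S_{t+1}-S_t}}\mid\mathcal F_t\bigr]
 \le\exp\bigl(-\kappa\ip w{\Gamma S_t}+2K^2\ip w{\Gamma w}+\delta\bigr).
\]
Let $\mathcal A_t$ be the event that $S_0,\dots,S_{t-1}$ are safe. For $t\le1/\delta$ and every vector $w$,
\[
 \Pr\Bigl(\mathcal A_t\text{ and }|\ip w{S_t}|>\frac{|w|}{2\kappa\sqrt\ell}\Bigr)\le2e^{1-9\Lambda}.
\]
\end{lemma}

\begin{proof}
Put $\rho=2K^2/\kappa$. We claim that
$\E[e^{\ip w{S_t}}\mathbf1_{\mathcal A_t}]\le e^{\rho|w|^2+\delta t}$ for all
$|w|\le1/(K\sqrt\ell)$. This is clear for $t=0$. Let $w'=w-\kappa\Gamma w$. Since
$0\le\kappa\Gamma\le I$, we have $|w'|^2\le|w|^2-\kappa\ip w{\Gamma w}$. The hypothesis and the claim
for $t$ and $w'$ give
\[
 \E[e^{\ip w{S_{t+1}}}\mathbf1_{\mathcal A_{t+1}}]
 \le e^{2K^2\ip w{\Gamma w}+\delta}\,\E[e^{\ip{w'}{S_t}}\mathbf1_{\mathcal A_t}]
 \le e^{\rho|w|^2+\delta(t+1)}.
\]
This proves the claim. Now rescale a given nonzero $w$ to have length $1/(8K^2\sqrt\ell)$. Then
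$\rho|w|^2=9\Lambda$ and $|w|/(2\kappa\sqrt\ell)=18\Lambda$. Apply Markov's inequality for $w$ and $-w$.
\end{proof}

\section{Proofs of Theorems}

\subsection{Tools}

Take the data of Theorem~\ref{main}. Call $r$ \emph{slow} if $\phi_r$ is treated as slow, and
\emph{monotone} otherwise. List $M$ as $r_1<r_2<\cdots$. For $k\ge10$ define
\[
 b_i=r_i^{k!}\quad(i\le k),\qquad\beta=\lceil\log b_k\rceil,\qquad\eta=1/k,\qquad\omega=100k2^\beta .
\]
Choose integers $P_1,\dots,P_k\ge\max(P_0,22/\eta)$ proportional to $c_{r_1},\dots,c_{r_k}$. Their sum
$P$ satisfies $P_i/P\ge c_{r_i}$.

A stage of the construction has two parameters, $k$ and $\Lambda$. Lemmas~\ref{exists}
and~\ref{estimate} below hold when $\Lambda$ exceeds a constant, and Lemma~\ref{estimate} has a
constant in its error term. Both constants are computable from $k$ and the $c_r$. Let $C_k$ be a
computable bound for them, for $\beta$ and for $P\omega$.

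\subsection{Proof of Theorem~\ref{main}}

We construct nested intervals by stages.

\medskip\noindent\emph{Initial stage.} The current interval is $[0,1]$.

\medskip\noindent\emph{Stage $e\ge1$.} Let $\Lambda=2^e$. In the interior of the current interval
take a closed rational interval $J_0$ of length $2^{-2^\Lambda}$. Let $k$ be the greatest integer in
$[10,e]$ with $C_k^2\le\Lambda$. If there is none, the stage ends with $J_0$. Note that $k$ tends to
infinity with $e$. Put
\[
 u=\omega\Lambda,\qquad K=Pu\le\Lambda^{3/2},\qquad T_t=2^\Lambda+tK,
\]
and let $t_*$ be greatest with $T_{t_*}<2^{2\Lambda}$.

We define random intervals $J_0\supseteq J_1\supseteq\dots\supseteq J_{t_*}$, with left endpoints
$\xi_t$. \emph{Step} $t$ leads from $J_t$ to $J_{t+1}$. It consists of $k$ consecutive passages from
$T_t$ to $T_{t+1}$, the $i$th in base $b_i$ with parameter $P_i$. The rows of the step are the rows of
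these passages.

It remains to fill the available cells. Fix $i$ and write $r=r_i$, $b=b_i$. Let $\ell$ be least with
$b^\ell\ge2^{3\Lambda}$, and let $v$ be the length of a cell in base $b$. Then
$b^\ell\le2^{4\Lambda}\le2^{u/10}$ and $\ell/v\le8/\omega$. Take $g,\Gamma,\gamma,\kappa$ as in
Section~3, and put $N_t=\lceil T_t/\log r\rceil$.

\begin{enumerate}
\item If $r$ is monotone, put $\epsilon_t=0$. Step $t$ is \emph{active} for $r$ if
$\Delta_r(\xi_t;N_t)$ is less than a fixed integer approximation to $\phi_r(N_t)$, accurate to
within $1$.

\item If $r$ is slow, no step is active for $r$. Take a rational within $2^{-2\Lambda}$ of
$(\phi_r(N_{t+1})-\phi_r(N_t))/\osc\tau_r$, and let $\epsilon_t$ be the point of $[-1/2,1/2]$ nearest
to it.

\item In an active step, all available cells in base $b$ except the first are filled with zeros. We
call these the \emph{zero cells} of $r$. In other steps they receive independent uniform digits.

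\item The first available cell receives independent uniform digits, except in its $2\ell$th position.
Let $z$ be the word of length $\ell$ ending there. Given $z^-$, its last letter has probability
\begin{equation}\label{tilt}
 \frac1b\bigl(1-\kappa\ip{S_t}{g(z)}+\epsilon_t\chi(z_\ell)\bigr)
\end{equation}
if the vector $S_t$ defined below is safe. If $S_t$ is not safe, this letter is uniform too.
\end{enumerate}

A row in base $b$ is \emph{ordinary} if its window meets no zero cell of $r$. A window that meets a
zero cell belongs to a row of the same passage. For $t\le t_*-2$ put
\[
 X_t=\sum_ng(z^{(n)})-\epsilon_t\gamma,\qquad S_0=S_1=0,\qquad S_{t+2}=S_t+X_t,
\]
where $n$ runs over the ordinary rows of step $t$ and $z^{(n)}$ is the window of $\xi_{t+2}$ at $n$.
Even and odd steps are summed separately so that $S_t$ is known when step $t$ begins.

An outcome is \emph{good} if the following hold for each of the $k$ bases $b$.
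\begin{itemize}
\item[(G1)] $|\ip w{S_t}|\le|w|/(2\kappa\sqrt\ell)$ for all $t\le t_*$ and all $w$ of the form $g(z)$ or
$w_\theta$.
\item[(G2)] For $t\le t_*-2$, all points of $J_{t+2}$ have the same windows at the rows of step $t$.
\end{itemize}
There are finitely many outcomes, and goodness is decidable. The stage ends with the interval
$J_{t_*}$ of the first good outcome.

\begin{lemma}\label{exists}
There is a good outcome.
\end{lemma}

\begin{proof}
Fix $b$, condition on the choices before step $t$, and suppose that $S_t$ is safe. This determines the
ordinary rows of the step. By Lemma~\ref{passage}, the window at each of them has a law within
$2^{-u/2}$ of one of the following. If it avoids the biased position in \eqref{tilt}, the law is
uniform. If it ends at that position, the law has density at most $2$ relative to the uniform law, and
$g$ has mean $-\kappa\Gamma S_t+\epsilon_t\gamma$. If it contains that position earlier, the law again
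has density at most $2$. Its last letter is then uniform and independent of the others, so $g$ has
mean zero.

The vector $X_t$ is a sum of at most $K$ terms of length at most $\sqrt\ell$. Let
$|w|\le1/(K\sqrt\ell)$. Then $|\ip w{X_t}|\le1$, and, using the Cauchy--Schwarz inequality for the
second estimate,
\[
 \E\ip w{X_t}\le-\kappa\ip w{\Gamma S_t}+2\cdot2^{-u/2},\qquad
 \E\ip w{X_t}^2\le2K^2\ip w{\Gamma w}+2^{-u/2}.
\]
No information about the joint law of different windows is needed here. Since $e^x\le1+x+x^2$ for
$|x|\le1$, Lemma~\ref{balance} applies with $\delta=3\cdot2^{-u/2}$, both to the even steps and to the
odd steps. At the first $t$ for which (G1) fails, all earlier vectors are safe. There are at most
$2^{2\Lambda}$ values of $t$ and $3\cdot2^{4\Lambda}$ vectors $w$. So (G1) fails for some base with
probability at most $6k\,2^{6\Lambda}e^{1-9\Lambda}$.

Let $n$ be the last row of step $t$. If (G2) fails for $t$, then $J_{t+2}$ contains a multiple of
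$b^{-n-\ell}$, and
\[
 \|b^{n+\ell}\xi_{t+2}\|\le b^{n+\ell}|J_{t+2}|\le2^{11u+\beta-K}<b^{-\ell}.
\]
The window of $\xi_{t+2}$ at $n+\ell$ then consists entirely of zeros or entirely of digits $b-1$.
But $n+\ell$ is a row of the first passage of step $t+1$, and its window ends before the available
cells of that passage. By Lemma~\ref{passage} the event has probability at most $2b^{-\ell}+2^{-u/2}$.
So (G2) fails with probability at most $3k2^{-\Lambda}$. For large $\Lambda$ the two probabilities
add up to less than $1$.
\end{proof}

The intervals shrink to a real $\xi$, which lies in all of them and is computable from the data. From
now on we omit $\xi$ from $F_q$ and $\Delta_q$. A position in base $r^{k!}$ consists of $k!$ positions
in base $r$. Let $Z_r(N)$ be the number of positions up to $N$ in base $r$ that lie in zero cells of
$r$. Let $A_r(N)$ be the sum of the numbers $\epsilon_t$ for $r$ over all steps, of all stages, with
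$N_t<N$.

\begin{lemma}\label{estimate}
Consider a stage with parameters $k$ and $\Lambda$. Let $r\in\{r_1,\dots,r_k\}$ and $q=r^j$, where $j$
divides $k!$. Let
$\lceil2^\Lambda/\log q\rceil\le N\le N'\le\lceil2^{2\Lambda}/\log q\rceil$, and put
\[
 \zeta=\frac{Z_r(jN')-Z_r(jN)}j,\qquad a=A_r(jN')-A_r(jN).
\]
Then for $2^{-2\Lambda}\le\theta\le1$, and for all $\theta\in[0,1]$ if $r$ is slow,
\[
 \bigl|F_q(N',\theta)-F_q(N,\theta)-(1-\theta)\zeta-a\tau_q(\theta)\bigr|\le\zeta/k+C_k\Lambda^4 .
\]
\end{lemma}

\begin{proof}
Write $b=r^{k!}=q^h$. Implied constants in this proof depend computably on $k$ and the $c_r$. At the
cost of an error $O(K)$, we may replace $[N,N')$ by the indices $hn+d$, where $0\le d<h$ and $n$ runs
over the rows in base $b$ of the steps $t_1\le t<t_2$, with $t_2<t_*$. If these steps contain $m$ zero
cells, we may take $\zeta=hvm$ and $a=\sum_{t_1\le t<t_2}\epsilon_t$.

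By (G2), the sum of $g$ over the windows of $\xi$ at the ordinary rows is
\[
 S_{t_2}+S_{t_2+1}-S_{t_1}-S_{t_1+1}+a\gamma .
\]
These rows form at most $m+1$ intervals. By (G1), each $|\ip{w_\theta}{S_t}|$ is at most
$\sqrt b/(2\kappa)=O(\Lambda^4)$. Lemma~\ref{blocks} now gives
\begin{equation}\label{ordinary}
 \Bigl|\sum_{n\text{ ordinary}}\bigl(\mathbf1[\{b^n\xi\}<\theta]-\theta\bigr)-a\tau_b(\theta)\Bigr|
 \le3\ell m+O(\Lambda^4)
\end{equation}
when $\theta$ is a multiple of $b^{-\ell}$. The estimate extends to every $\theta$. Indeed, the count is
monotone in $\theta$, the number of rows and $|a|$ are at most $2^{2\Lambda}$, and between consecutive
multiples both $\theta$ and $\tau_b(\theta)$ vary by at most $(\ell+4)2^{-3\Lambda}$.

The condition $\{q^{hn+d}\xi\}<\theta$ says that $\{b^n\xi\}$ lies in a union of $q^d\le b$ intervals.
By \eqref{ordinary} and \eqref{tau}, the ordinary rows contribute $a\tau_q(\theta)$ to the increment of
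$F_q$, with error at most $6bh\ell m+O(\Lambda^4)$. If $r$ is slow, there are no other rows.

Otherwise there are between $mv$ and $m(v+\ell)$ other rows. At least $m(v-\ell)$ of them have a window
of zeros, and for these $\{q^{hn+d}\xi\}<b^{1-\ell}\le2^{-2\Lambda}\le\theta$. So the other rows
contribute $(1-\theta)\zeta$, with error at most $2h\ell m$. Finally,
$(6b+2)h\ell m\le56b\,\zeta/\omega\le\zeta/k$.
\end{proof}

We now check the three assertions for a fixed $q=r^j$. Lemma~\ref{estimate} applies at all large stages.
We have $C_k\Lambda^4\le\Lambda^5$, and $\Lambda$ doubles from one stage to the next. So these errors,
summed over the stages up to index $N'$, are $O((\log N')^5)$. We write $E$ for any nonnegative
quantity of this order. Finitely many stages contribute only a constant.

\medskip\noindent\emph{Slow bases.} At a large stage, $N_{t+1}-N_t\le\Lambda^{3/2}+1$ and
$\log N_t\ge\Lambda-O(1)$. So the truncation to $[-1/2,1/2]$ has no effect, and $A_r(jN')$ is within $E$
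of $\phi_r(jN')/\osc\tau_r$. Lemma~\ref{estimate} gives, for all $\theta$,
\[
 \Bigl|F_q(N',\theta)-\frac{\phi_r(jN')}{\osc\tau_r}\,\tau_q(\theta)\Bigr|\le E .
\]
This proves (1) and (2), with $\mu_q=\osc\tau_q/\osc\tau_r$. A slow function is $o(N)$, so (3) follows.

\medskip\noindent\emph{Monotone bases.} Here $A_r=0$. Fix a small $\epsilon>0$. Let $N^*$ be the first
index in base $q$ of a stage from which on Lemma~\ref{estimate} applies and both $1/k$ and
$2^{-2\Lambda}$ are at most $\epsilon$. For $N^*\le N\le N'$, define $\zeta$ as in the lemma and put
$G(\theta)=F_q(N',\theta)-F_q(N,\theta)$. Let $\theta_N$ be the value of $2^{-2\Lambda}$ at the stage
containing $N$. Summing over stages gives
\begin{align}
 G(\theta)&\le(1-\theta+\epsilon)\zeta+E&&\text{for all }\theta,\label{up}\\
 G(\theta)&\ge(1-\theta-\epsilon)\zeta-E&&\text{for }\theta\ge\theta_N,\label{low}\\
 G(\theta)&\ge\min(0,1-\theta-\epsilon)\,\zeta-E&&\text{for all }\theta.\label{floor}
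\end{align}
For the small values of $\theta$ in \eqref{up} and \eqref{floor}, note that a stage has at most
$2^{2\Lambda}$ indices. Its contribution to $G(\theta)$ for $\theta<2^{-2\Lambda}$ is therefore at least
$-1$, and exceeds its contribution to $G(2^{-2\Lambda})$ by at most $1$.

Take $N=N^*$, and use \eqref{low} at $\theta=\epsilon$ and at $\theta=1/q$. Since $\epsilon$ is
arbitrary, we obtain
\begin{equation}\label{zeros}
\begin{aligned}
 \Delta_q(N')&=(1+o(1))\,Z_r(jN')/j+O((\log N')^5),\\
 F_q(N',1/q)&=(1-1/q+o(1))\,Z_r(jN')/j+O((\log N')^5).
\end{aligned}
\end{equation}
Once (1) is proved, \eqref{zeros} for $q=r$ gives $Z_r(N')=(1+o(1))\phi_r(N')+O((\log N')^5)$. Then
\eqref{zeros} gives (2), with $\mu_q=1/j$, and (3). So let $q=r$.

We first show that zero cells raise the discrepancy at almost full rate:
\begin{equation}\label{growth}
 \Delta_r(N')\ge\Delta_r(N)+(1-6\epsilon)\zeta-E .
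\end{equation}
Apply \eqref{up}--\eqref{floor} between $N^*$ and $N$. For $\theta\ge3\epsilon$ they give
$F_r(N,\theta)\le F_r(N,\epsilon)+E$. For $\theta<\theta_N$ we have
$F_r(N,\theta)\le F_r(N,\theta_N)+1$. So the supremum of $F_r(N,\cdot)$ is attained, to within $E$, at
some $\theta'\in[\theta_N,3\epsilon]$. Also $F_r(N,\theta)\ge-E$ for $\theta\le1-\epsilon$, and
$F_r(N,1)=0$. So the infimum is attained, to within $E$, at some $\theta''\ge1-\epsilon$. Between $N$
and $N'$ we have $G(\theta')\ge(1-4\epsilon)\zeta-E$ and $G(\theta'')\le2\epsilon\zeta+E$. This
proves \eqref{growth}.

Next, the test for an active step is accurate. We have $|\xi-\xi_t|\le2^{\beta-T_t}$. So for all but
$2u$ of the indices $n<N_t$, the points $r^n\xi$ and $r^n\xi_t$ differ by at most $2^{-u}$. Discrepancy
over intervals equals discrepancy over arcs of the circle, and hence
\[
 |\Delta_r(\xi;N_t)-\Delta_r(\xi_t;N_t)|\le2u+2^{1-u}N_t\le2u+1 .
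\]

For the upper bound in (1), let $N$ be the last value $N_t\in[N^*,N']$ of an active step, or $N^*$ if
there is none. Then $\Delta_r(N)\le\phi_r(N)+E$ and $\zeta\le E$. By \eqref{up}, \eqref{floor} and the
monotonicity of $\phi_r$,
\[
 \Delta_r(N')\le\Delta_r(N)+E\le\phi_r(N')+E .
\]

For the lower bound, fix $\epsilon$ so that $c=(1-6\epsilon)(1-8\epsilon)c_r>\sigma(\phi_r)$. Take $N^*$
so large that all later increments of $\phi_r$ are at most $c$. If $r=r_i$, the zero cells of an active
step occupy at least
\[
 \bigl((1-6\eta)P_i-1\bigr)\frac{u-\beta}{\log r}\ge(1-8\eta)\,c_r\,\frac K{\log r}
\]
positions in base $r$. Let $N$ be the last value $N_t\in[N^*,N']$ of a step that is not active, or $N^*$
if there is none. Then $\Delta_r(N)\ge\phi_r(N)-E$. Complete active steps cover all but $E$ of the
positions between $N$ and $N'$, so $\zeta\ge(1-8\epsilon)c_r(N'-N)-E$. By \eqref{growth},
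\[
 \Delta_r(N')\ge\phi_r(N)+c(N'-N)-E\ge\phi_r(N')-E .
\]
This completes the proof.\qed

\subsection{Proof of Theorem~\ref{logic}}

From the formulas we obtain uniformly computable sets $H_r$ and $H_{r,y}$ of positive integers, for
$y\ge1$, with two properties. The set $H_r$ is infinite exactly when $r\notin R_0$. Some $H_{r,y}$ is
infinite exactly when $r\notin R$.

For $m\in H_r$, let $m^-$ be the preceding element of $H_r$, or $0$ if there is none. Let $y(m)$ be the
least $y\le m$ such that $H_{r,y}$ meets $(m^-,m]$, or $m$ if there is none. Put $\phi_r(0)=0$. Let
$\phi_r$ have increments $2^{-r-1}/y(m)$ on $[2^m,2^{m+1})$ for $m\in H_r$, and increments zero
elsewhere.

If $r\in R_0$, then $\phi_r$ is bounded. If $r\in R\setminus R_0$, then $y(m)\to\infty$, so
$\phi_r(N)=o(N)$. On the other hand, $\phi_r(2^{m+1})\ge2^{m-r-1}/m$ for infinitely many $m$. If
$r\notin R$, then $H_r$ is infinite and $y(m)$ is bounded on an infinite subset of it, so $\phi_r(N)$
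is not $o(N)$. Apply Theorem~\ref{main} with $c_r=2^{-r}$, treating all bases as monotone.\qed

\subsection{Proof of Theorem~\ref{borel}}

We follow the reduction in \cite{BS}. Write a $\mathbf\Sigma^0_4$ subset of Cantor space as
$\bigcup_iB_i$, where the $B_i$ are uniformly $\Pi^0_3$ in an oracle $p$. For a point $x$, carry out the
proof of Theorem~\ref{logic} relative to $(x,p)$, with $R_0=\emptyset$ and $R=\{r_i:x\in B_i\}$. One
algorithm computes the resulting real $\xi(x)$ for all $x$, so the map $x\mapsto\xi(x)$ is continuous. If
$x\in\bigcup_iB_i$, then $\xi(x)\in U$. Otherwise $\xi(x)\notin U'$. This is a reduction to every set
between $U$ and $U'$. The same argument, applied without oracles to a $\Sigma^0_4$ sentence, gives the
reduction for indices. Normality and simple normality to a given base are $\Pi^0_3$ conditions, which
gives the upper bounds for $U$ and $U'$.\qed

\subsection{Proof of Theorem~\ref{rates}}

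In both parts we apply Theorem~\ref{main} with $c_r=2^{-r}$, treating all bases as monotone.

For (1), write $s=r^j$ with $r\in M$. Let
$\phi_r(N)=\sum_{n=1}^N\bigl(\sqrt{f(n)}+n^{-1/2}\bigr)$, and let the other functions be zero. All
slopes are zero, so $\xi$ is absolutely normal. Since $\phi_r(jN)\ge N\sqrt{f(N)}+\sqrt N$, we have
$\Delta_s(\xi;N)>Nf(N)$ for large $N$.

For (2), let $\phi_r=0$ for $r\in M\cap R$, and let $\phi_r(N)=2^{-r-1}N$ for $r\in M\setminus R$.\qed

\end{document}
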